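# The first cohomology of smooth schemes, with application to the classification of Picard groups

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $A$ be a finitely generated commutative ring. We show that the $A$-modules of the form $H^1(X,\mathcal O_X)$, with $X$ smooth and quasi-projective over $A$, are exactly the recursively presented ones. Given such a module $M$, one can arrange that $H^1(X_B,\mathcal O)\cong M\otimes_AB$ for every $A$-algebra $B$, and that the dimension of $X$ does not depend on $M$. It follows that no algorithm decides whether $H^1(X,\mathcal O_X)$ vanishes, for smooth varieties over $\mathbb Q$ or over $\mathbb F_p$. We also prove that an abelian group is the Picard group of a scheme of finite type over $\mathbb Z$ if and only if it is recursively presented. After adding a fixed free summand, every such group is the Picard group of a scheme which is smooth over $\mathbb Z[\varepsilon]/(\varepsilon^2)$.

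## Cohomology of smooth schemes (introductory remarks)

An $A$-scheme $X$ defines a functor $B\mapsto H^1(X_B,\mathcal O)$ on commutative $A$-algebras. If $X$ is proper and flat, this functor is module-coherent and upper semicontinuous ([9] §7). Answering a question of Artin, Jaffe showed there that coherence of cohomology can fail for a sheaf which is not flat. Here we keep flatness, and even smoothness, but give up properness.

Some finiteness survives in special cases. If $X$ is open in a smooth affine $\mathbb Z$-scheme, then $H^1(X,\mathcal O_X)$ has $p$-torsion for only finitely many primes $p$, by a theorem of Bhatt, Blickle, Lyubeznik, Singh and Zhang [3]. For singular rings, Singh [15] and Katzman [10] found local cohomology modules with infinitely many associated primes, and Bhatt and Ma [4] recently found ones whose support is not closed. These papers produce particular modules. Our aim is to find all the modules which occur, under the requirements that the scheme be smooth and the sheaf be its structure sheaf.

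There is one evident restriction. A machine can list the Čech cocycles of $X$, and also the coboundaries, so $H^1(X,\mathcal O_X)$ is *recursively presented*. The main theorem (4.1) says that there is no other restriction, and that the realization can be made compatible with all base changes.

For example, there is a smooth $\mathbb Z$-scheme with $H^1(X,\mathcal O_X)=\mathbb Q$. Its generic fiber has $h^1(\mathcal O)=1$, while every closed fiber has $h^1(\mathcal O)=0$. Another consequence (4.3) is that neither the vanishing nor the nonvanishing of $H^1(X,\mathcal O_X)$ is semidecidable for smooth varieties.

The proof has three steps. In §1 we present $M$ by finitely many families of relations over a polynomial ring, where some families use multipliers in which one variable is absent. Maps of coherent sheaves on an affine scheme cannot express this. In §2 and §3 we construct a smooth scheme on which maps of vector bundles can. It contains a closed affine line on which every global function is constant, and yet it satisfies Serre vanishing and has $H^1(\mathcal O)=0$. In §4 we turn the resulting cokernel into the cohomology of a structure sheaf.

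Several ingredients are borrowed. The form of the answer is modelled on Higman's theorem [7] and on the work of Baumslag, Dyer and Miller [2] on the homology of finitely presented groups. Counter machines are due to Minsky [13], and their simulation in modules was used by Kharlampovich [11]. The use of a non-torsion line bundle on a cubic in a blown-up plane goes back to Zariski [16], and the use of syzygy bundles to prescribe $H^1$ goes back to Horrocks [8]. The closest geometric construction is that of [4]. Bhatt and Ma also sum the cohomology of the powers of a non-torsion line bundle on a surface, and they too must remove the contribution of the zeroth power. They do this by a quotient or a contraction, which creates singularities.

## Picard groups (introductory remarks)

Claborn [5] showed that the Picard group of a Dedekind domain can be any abelian group. For schemes of finite type much more is true. Jaffe ([9] §10) described the Picard groups of schemes of finite type over a finite field. Guralnick, Jaffe, Raskind and Wiegand [6] gave structure theorems over finitely generated fields.

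Over $\mathbb Z$, Jaffe proved that if $X$ is reduced or affine, then only finitely many primes occur in the torsion of $\operatorname{Pic}(X)$. He left open the case of arbitrary $X$. One can see that the statement fails in general by thickening the examples of [4].

We give the complete classification (5.1): the Picard groups of schemes of finite type over $\mathbb Z$ are the recursively presented abelian groups. The main theorem shows moreover (5.2) that every possible torsion subgroup already occurs for a smooth scheme over the dual numbers. The sets of primes which occur are exactly the $\Sigma^0_2$ sets (5.5).

**Conventions**

- $A$ is a finitely generated commutative ring, and $B$ is any commutative $A$-algebra. We have $0\in\mathbb N$.
- Unadorned products of schemes and tensor products of groups are over $\mathbb Z$. A subscript $B$ denotes base change, and $X[\varepsilon]=X\times\operatorname{Spec}\mathbb Z[\varepsilon]/(\varepsilon^2)$.
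- $\mathbb V(\mathcal E)=\mathbf{Spec}\operatorname{Sym}\mathcal E$, so that $H^i(\mathbb V(\mathcal E),\mathcal O)=\bigoplus_{m\ge0}H^i(\operatorname{Sym}^m\mathcal E)$.
- A sheaf is *acyclic* if its cohomology vanishes in positive degrees. We write $\mathcal L^m$ for a tensor power and $\mathcal L^{\oplus m}$ for a direct sum.
- "R.e." means recursively enumerable; see [14] for recursion theory. Elements of a finitely generated ring are represented by polynomials over $\mathbb Z$, and their equality is decidable ([1] Ch. 4).

## 1. Recursively presented modules

In this section we replace an infinite presentation by a finite one of a special kind.

**Definition.** An $A$-module is *recursively presented* if it is isomorphic to the quotient of $A^{\oplus\mathbb N}$ by the submodule generated by an r.e. set. This submodule is then itself r.e.

Given $n$, let $R=R_0=A[x_1,\dots,x_n]$. For $1\le i\le n$, let $R_i\subset R$ be the ring of polynomials which do not involve $x_i$.

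**Definition.** A *counter presentation* of an $A$-module $M$, of *type* $(n,r;i_1,\dots,i_l)$, consists of elements $\rho_1,\dots,\rho_l\in R^{\oplus r}$ and an isomorphism of $A$-modules
$$M\cong R^{\oplus r}/(R_{i_1}\rho_1+\dots+R_{i_l}\rho_l).$$

**Proposition 1.1.** *Every recursively presented $A$-module has a counter presentation, of a type which depends only on $A$.*

We need two lemmas. A *counter machine* with $n$ counters has a finite set of states, one of which is the halting state $h$. Each other state $w$ carries one instruction, of one of the following forms:

- (I) increase counter $i$ by one and go to $w'$;
- (D) if counter $i$ is positive, decrease it by one and go to $w'$; otherwise go to $w''$.

A *configuration* is a pair $(w,m)$, where $w$ is a state and $m\in\mathbb N^n$.

**Lemma 1.2.** *Let $u_1,u_2,u_3:\mathbb N^2\to\mathbb N$ be primitive recursive. There is a counter machine with $n\geq2$ counters, and with states $s_1,s_2,s_3$, such that:*

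(a) *the machine halts from every configuration;*

(b) *for every $m\in\mathbb N^n$, the machine started at $(s_k,m)$ halts with counters $(u_k(m_1,m_2),0,\dots,0)$.*

*Proof.* Call a program *bounded* if it is built from increments and the empty program by concatenation and by the construction

> $\mathrm{loop}(i,\Pi)$: while counter $i$ is positive, decrease it by one and run $\Pi$,

where $\Pi$ does not mention counter $i$. A bounded program is a counter machine in the evident way. It terminates when started at any of its instructions, with any values of the counters. This follows by induction on its construction: in $\mathrm{loop}(i,\Pi)$ the current pass through $\Pi$ ends, and each further pass lowers counter $i$.

A loop with empty body clears a counter. To copy counter $i$ into a different counter $j$, first clear $j$ and an auxiliary counter $t$. Then loop on $i$, increasing both $j$ and $t$. Finally loop on $t$, increasing $i$. To repeat a program as many times as the current value of counter $i$, copy $i$ into a new counter and loop on that.

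Thus every loop program in the sense of Meyer and Ritchie translates into a bounded program. Loop programs compute all primitive recursive functions [12].

Take a bounded program for $u_k$ with inputs in counters $1$ and $2$, using the same $n$ for all three values of $k$. Precede it by clearing the other counters. Follow it by copying the output into counter $1$ and clearing the rest. Now identify the halting states of the three programs. $\square$

Let $\alpha_1,\dots,\alpha_d$ generate $A$ as a ring, and let $\alpha_0=1$.

**Lemma 1.3.** *Let $\mu_0,\mu_1,\dots$ be a list of all elements of an $A$-module $M$, with repetitions allowed. For $0\le\nu\le d$, let*
$$\Sigma_\nu=\{(a,b,c)\in\mathbb N^3:\mu_a+\alpha_\nu\mu_b=\mu_c\}.$$
*Then $M$ is presented by generators $g_0,g_1,\dots$ and the relations $g_a+\alpha_\nu g_b=g_c$ for $(a,b,c)\in\Sigma_\nu$.*

*Proof.* Let $M'$ be the module with this presentation. If $\mu_b=0$, then $(b,b,b)\in\Sigma_0$, so $g_b=0$. Hence $\mu_a=\mu_c$ implies $g_a=g_c$, and $\mu_k\mapsto g_k$ is a well-defined map $M\to M'$. It is additive and commutes with each $\alpha_\nu$, so it is $A$-linear. It is inverse to the natural map $M'\to M$. $\square$

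*Proof (of 1.1).* Write $M$ as a quotient of $A^{\oplus\mathbb N}$ by an r.e. submodule. Fix a computable list $v_0=0,v_1,\dots$ of the elements of $A^{\oplus\mathbb N}$, and let $\mu_k$ be the image of $v_k$. Each $\Sigma_\nu$ is r.e. and contains $(0,0,0)$.

Define $u=(u_1,u_2,u_3):\mathbb N^2\to\mathbb N^3$ as follows. Given $(\kappa,j)$, decode $j$ as a quadruple $(a,b,c,t)$. Let $u(\kappa,j)=(a,b,c)$ if Turing machine number $\kappa$ halts on $(a,b,c)$ within $t$ steps, and let $u(\kappa,j)=(0,0,0)$ otherwise. This function is primitive recursive and does not depend on $M$. If $\kappa_\nu$ is the number of a machine which halts exactly on $\Sigma_\nu$, then
$$\Sigma_\nu=\{u(\kappa_\nu,j):j\in\mathbb N\}.$$

Apply (1.2) to $u$. Consider the free $R$-module with a basis vector $e_w$ for each state $w$. Its $A$-basis $\{x^me_w\}$ is indexed by the configurations. We divide by three sorts of submodules.

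First, for each instruction (I) take $R_0(e_w-x_ie_{w'})$. For each instruction (D) take
$$R_0(x_ie_w-e_{w'})\quad\text{and}\quad R_i(e_w-e_{w''}).$$
The sum of these submodules is spanned over $A$ by the differences between a non-halting configuration and its successor. By (1.2a), the quotient is $A$-free on the halting configurations. The isomorphism sends each configuration to the one at which it halts.

Second, take $R_0\,x_ie_h$ for $2\le i\le n$. The quotient is now $A$-free on the elements $g_k=x_1^ke_h$.

Third, for $0\le\nu\le d$ take
$$R_1\,x_1^{\kappa_\nu}(e_{s_1}+\alpha_\nu e_{s_2}-e_{s_3}).$$
By (1.2b), the image of this submodule is spanned by the elements $g_a+\alpha_\nu g_b-g_c$ with $(a,b,c)\in\Sigma_\nu$. By (1.3), the final quotient is $M$. Only the exponents $\kappa_\nu$ depend on $M$. $\square$

## 2. An affine line on which all functions are constant

In this section we construct the scheme which will account for the difference between $R_i$ and $R$.

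**Theorem 2.1.** *There exist a smooth quasi-projective $\mathbb Z$-scheme $W$, an ample line bundle $\mathcal H$ on $W$, a closed subscheme $\ell=\operatorname{Spec}\mathbb Z[x]$ of $W$, and a trivialization of $\mathcal H|_\ell$, such that:*

(a) *$H^1(W,\mathcal O_W)=0$, and $H^i(W,\mathcal O_W)$ is torsion-free for all $i$;*

(b) *$\mathcal H^a$ is acyclic for all $a\ge1$;*

(c) *the image of the restriction map $H^0(W,\mathcal H^a)\to\mathbb Z[x]$ is $\mathbb Z$ if $a=0$, and is $\mathbb Z[x]$ if $a\ge1$.*

We begin with two standard facts.

**Lemma 2.2.** *Let $\mathcal F$ and $\mathcal G$ be quasi-coherent sheaves on quasi-compact separated schemes $T$ and $T'$. Assume that $\mathcal F$ is flat over $\mathbb Z$ and has torsion-free cohomology groups. Then*
$$H^k(T\times T',\mathcal F\boxtimes\mathcal G)=\bigoplus_{i+j=k}H^i(T,\mathcal F)\otimes H^j(T',\mathcal G).$$

*Proof.* The left side is computed by the tensor product of the Čech complexes for finite affine covers. The first of these complexes has torsion-free terms and torsion-free cohomology. Apply the Künneth formula for complexes. $\square$

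**Lemma 2.3.** *Let $\mathcal A$ be an ample line bundle on a separated noetherian scheme. Assume that $\mathcal A^a$ is acyclic for all $a\geq1$. Then for every coherent sheaf $\mathcal F$, the sheaf $\mathcal F\otimes\mathcal A^a$ is acyclic for all large $a$.*

*Proof.* Choose a surjection $(\mathcal A^{-c})^{\oplus N}\to\mathcal F$, with kernel $\mathcal F'$. For $i\ge1$ and $a>c$, the group $H^i(\mathcal F\otimes\mathcal A^a)$ embeds in $H^{i+1}(\mathcal F'\otimes\mathcal A^a)$. The cohomology of all coherent sheaves vanishes above some fixed degree, so descending induction on $i$ gives the result. $\square$

Let $\Lambda=\mathbb Z[q,q^{-1}]$.

**Lemma 2.4.** *There exist a scheme $S$, obtained from $\mathbb P^2_\Lambda$ by nine successive blow-ups along sections, an effective Cartier divisor $C\subset S$ which is flat over $\Lambda$ and has a $\mathbb Z$-point, and a globally generated ample line bundle $\mathcal H_S$, such that:*

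(a) *for $m\ge1$, the cohomology of $\mathcal O_S(mC)|_C$ is concentrated in degree $1$, where it is a free abelian group;*

(b) *$\mathcal H_S^a(mC)$ is acyclic for all $a\ge1$ and $m\ge0$.*

*Proof.* Let $C\subset\mathbb P^2_\Lambda$ be the cubic with affine equation $v^2+uv=u^3$. It is parametrized by $u=s(s+1)$, $v=s^2(s+1)$. In terms of the coordinate $t=s/(s+1)$, it is $\mathbb P^1_\Lambda$ with the sections $0$ and $\infty$ identified. Let $\nu:\mathbb P^1_\Lambda\to C$ be the parametrization.

For a line bundle $\mathcal N$ on $C$, taking the difference of the values at $0$ and $\infty$ gives an exact sequence
$$0\to\mathcal N\to\nu_*\nu^*\mathcal N\to\mathcal N|_{\rm node}\to0.$$
Since $\operatorname{Pic}(\Lambda)=0$, we have $\nu^*\mathcal N\cong\mathcal O(k)$ for some $k$. If $k\ge1$, the sequence shows that $\mathcal N$ is acyclic. If $k=0$, then $\mathcal N$ is obtained from the trivial bundle by gluing with a unit $\lambda(\mathcal N)\in\Lambda^*$, which is multiplicative in $\mathcal N$. In that case its cohomology is that of the complex $\Lambda\to\Lambda$, in degrees $0$ and $1$, given by multiplication by $\lambda(\mathcal N)-1$.

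Let $\sigma_1$ and $\sigma_q$ be the sections $t=1$ and $t=q$. They lie in the smooth locus of $C$. When such a section $\sigma$ is blown up in the ambient surface, the strict transform of $C$ is isomorphic to $C$, and its normal bundle is twisted by $-\sigma$. Do this eight times with $\sigma_1$ and then once with $\sigma_q$, each time taking the section on the current strict transform. We obtain $C\subset S$, with normal bundle
$$\mathcal N=\mathcal O_C(3)(-9\sigma_1)\otimes\mathcal O_C(\sigma_1-\sigma_q).$$

The first factor has degree $0$ and is defined over $\mathbb Z$, so its unit is $\pm1$. The unit of the second factor is $q^{\pm1}$, because $(t-q)/(t-1)$ has the values $q$ and $1$ at $0$ and $\infty$. Hence $\lambda=\lambda(\mathcal N)$ is $\pm q^{\pm1}$. For $m\ge1$, the element $\lambda^m-1$ is a non-zero-divisor, and $\Lambda/(\lambda^m-1)$ is free abelian of rank $m$. This proves (a). The equations $q=t=1$ define a $\mathbb Z$-point of $C$.

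Since $S$ is projective over $\Lambda$, we may choose a very ample $\mathcal H_S$ all of whose positive powers are acyclic. For $a\ge1$, the restriction of $\mathcal H_S^a(mC)$ to $C$ has positive degree, so it is acyclic. Now (b) follows by induction on $m$. $\square$

*Proof (of 2.1).* Let $P=S\times S$. The product is over $\mathbb Z$, so there are two independent parameters $q$. Put
$$D_1=C\times S,\qquad D_2=S\times C,\qquad D=D_1\cap D_2=C\times C,$$
$$\mathcal L=\mathcal O_P(D_1+D_2),\qquad\mathcal G=\mathcal O_P(D_1)\oplus\mathcal O_P(D_2),\qquad\mathcal H_P=\mathcal H_S\boxtimes\mathcal H_S.$$
The Koszul complex of $D$, twisted by $\mathcal L$, is an exact sequence
$$0\to\mathcal O_P\to\mathcal G\xrightarrow{\ \beta\ }\mathcal L\to\mathcal L|_D\to0.$$

Call a sheaf on $P$ *positive* if it is a finite direct sum of line bundles $\mathcal H_P^a(m_1D_1+m_2D_2)$, with $a\ge1$ and $m_1,m_2\ge0$. The sheaf $\mathcal O_S$ is acyclic, since $S$ comes from $\mathbb P^2_\Lambda$ by blowing up smooth centers. By (2.2) and (2.4), we have:

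(i) $\mathcal O_P$ is acyclic, and so is every positive sheaf;

(ii) for $m\ge1$, the cohomology of $\mathcal L^m|_D$ is concentrated in degree $2$, where it is a free abelian group.

Let $z_1,\dots,z_N$ be sections which generate $\mathcal H_P$, and put $\mathcal G'=(\mathcal G\otimes\mathcal H_P)^{\oplus N}$. The map
$$(\beta,z_1,\dots,z_N):\ \mathcal G\longrightarrow\mathcal L\oplus\mathcal G'$$
is locally a split injection. Hence its cokernel $\mathcal E$ is a vector bundle. Let $W=\mathbb V(\mathcal E)$, with projection $\pi:W\to P$. Then $W$ is smooth and quasi-projective over $\mathbb Z$.

We prove (a). The sheaf $\operatorname{Sym}^m\mathcal E$ is resolved by the Koszul complex
$$K_m=\bigl[\ \wedge^2\mathcal G\otimes\operatorname{Sym}^{m-2}(\mathcal L\oplus\mathcal G')\to\mathcal G\otimes\operatorname{Sym}^{m-1}(\mathcal L\oplus\mathcal G')\to\operatorname{Sym}^m(\mathcal L\oplus\mathcal G')\ \bigr],$$
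placed in degrees $-2,-1,0$. Negative symmetric powers are zero. The projection $\mathcal L\oplus\mathcal G'\to\mathcal L$ maps $K_m$ onto the complex
$$\overline K_m=\bigl[\ \wedge^2\mathcal G\otimes\operatorname{Sym}^{m-2}\mathcal L\to\mathcal G\otimes\operatorname{Sym}^{m-1}\mathcal L\to\operatorname{Sym}^m\mathcal L\ \bigr].$$

Each term of the kernel is a sum of sheaves $\wedge^j\mathcal G\otimes\mathcal L^b\otimes\operatorname{Sym}^k\mathcal G'$, with $b\ge0$ and $k\ge1$. These are positive, hence acyclic. The kernel lies in degrees $\le0$, so it has no hypercohomology in positive degrees. Therefore
$$H^i(P,\operatorname{Sym}^m\mathcal E)\cong H^i(P,\overline K_m)\qquad(i\ge1).$$

There are three cases.

- $\overline K_0=\mathcal O_P$ is acyclic.
- $\overline K_1=[\mathcal G\to\mathcal L]$ has cohomology sheaves $\mathcal O_P$ in degree $-1$ and $\mathcal L|_D$ in degree $0$. By (i), $H^i(P,\overline K_1)\cong H^i(D,\mathcal L|_D)$ for $i\ge0$.
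- For $m\ge2$, the complex $\overline K_m$ is a resolution of $\mathcal L^m|_D$.

Thus
$$H^i(W,\mathcal O_W)\cong\bigoplus_{m\ge1}H^i(D,\mathcal L^m|_D)\qquad(i\ge1),$$
and (a) follows from (ii).

Next we construct $\ell$. The projection $\mathcal L\oplus\mathcal G'\to\mathcal L|_D$ kills the image of $\mathcal G$, so it induces a surjection $\mathcal E\to\mathcal L|_D$. Choose a $\mathbb Z$-point $\delta$ of $D$ and a generator $x$ of $\mathcal L|_\delta$. We have closed immersions
$$\ell=\operatorname{Spec}\mathbb Z[x]=\mathbb V(\mathcal L|_\delta)\subset\mathbb V(\mathcal L|_D)\subset W.$$
The restriction map $H^0(P,\operatorname{Sym}^m\mathcal E)\to\mathbb Zx^m$ factors through $H^0(D,\mathcal L^m|_D)$. By (ii), this group is zero for $m\ge1$. This proves the case $a=0$ of (c).

Finally, $\pi^*\mathcal H_P$ is ample, since $\pi$ is affine. For $a\ge1$, the terms of $K_m\otimes\mathcal H_P^a$ are positive, so $\operatorname{Sym}^m\mathcal E\otimes\mathcal H_P^a$ is acyclic. Hence $\pi^*\mathcal H_P^a$ is acyclic. By (2.3), applied to the ideal of $\ell$, there is some $a_0\geq 1$ such that for all $a\ge a_0$, every section of $\pi^*\mathcal H_P^a$ on $\ell$ extends to $W$. Let $\mathcal H=\pi^*\mathcal H_P^{a_0}$. It is trivial on $\ell$, and (b) and (c) hold. $\square$

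**Remark 2.5.** The cohomology of $\mathcal O_S(mC)|_C$ lies in degree $1$, where it would contribute to the group we wish to prescribe. Using two copies of $S$ moves it to degree $2$. The nonzero group $H^1(D,\mathcal O_D)$ does not appear, because $\overline K_0$ is $\mathcal O_P$ rather than $\mathcal O_D$.

## 3. Global sections

In this section we express a recursively presented module as the cokernel of a map between the sections of two vector bundles.

Let $(n,r;i_1,\dots,i_l)$ be the type given by (1.1). Let $Y=W^n$, and let $\mathcal A=\mathcal H\boxtimes\dots\boxtimes\mathcal H$, which is ample. Call a vector bundle on $Y$ *standard* if it is a finite direct sum of line bundles
$$\mathcal H^{a_1}\boxtimes\dots\boxtimes\mathcal H^{a_n}\qquad(a_1,\dots,a_n\ge0).$$
Tensor products and symmetric powers of standard bundles are standard.

By (2.1) and (2.2), the positive powers of $\mathcal A$ are acyclic. Also, a standard bundle $\mathcal F$ has torsion-free cohomology and satisfies $H^1(Y,\mathcal F)=0$. So for any quasi-coherent sheaf $\mathcal G$ on a quasi-compact separated scheme $T$, we have
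$$H^i(Y\times T,\mathcal F\boxtimes\mathcal G)=H^0(Y,\mathcal F)\otimes H^i(T,\mathcal G)\qquad(i=0,1).\tag{$*$}$$

**Proposition 3.1.** *There are standard bundles $\mathcal F_0=(\mathcal A^a)^{\oplus r}$ and $\mathcal F_1$ on $Y$ with the following property. For every recursively presented $A$-module $M$, there is a map $\varphi:(\mathcal F_1)_A\to(\mathcal F_0)_A$ such that*
$$\operatorname{Coker}\bigl[H^0(Y_B,(\mathcal F_1)_B)\to H^0(Y_B,(\mathcal F_0)_B)\bigr]\cong M\otimes_AB,$$
*naturally in the $A$-algebra $B$.*

*Proof.* By $(*)$, the sections of a standard bundle commute with base change. So it is enough to treat $B=A$. We omit the subscript $A$ on sheaves.

Every standard line bundle is trivialized on the closed subscheme $(\ell^n)_A=\operatorname{Spec}R$ of $Y_A$. By (2.1c) and (2.2), the image of the restriction map
$$H^0(Y_A,\mathcal H^{a_1}\boxtimes\dots\boxtimes\mathcal H^{a_n})\to R$$
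is the polynomial ring in those $x_i$ for which $a_i\ge1$.

Let $\mathcal T_0=\mathcal A$. For $1\le i\le n$, let $\mathcal T_i$ be the standard line bundle with $a_i=0$ and all other exponents equal to $1$. Then $H^0(Y_A,\mathcal T_i)$ has image $R_i$ in $R$, for $0\le i\le n$.

Choose a surjection from some $(\mathcal A^{-c})^{\oplus N}$ onto the ideal of $\ell^n$ in $Y$, and let $\mathcal K$ be its kernel. By (2.3), we may choose $a\ge\max(2,c)$ with $H^1(Y,\mathcal K\otimes\mathcal A^a)=0$. Taking sections and then tensoring with $A$, we get an exact sequence
$$H^0(Y_A,\mathcal A^{a-c})^{\oplus Nr}\to H^0(Y_A,\mathcal A^a)^{\oplus r}\to R^{\oplus r}\to0.$$
Put
$$\mathcal F_0=(\mathcal A^a)^{\oplus r},\qquad\mathcal F_1=(\mathcal A^{a-c})^{\oplus Nr}\oplus\mathcal T_{i_1}\oplus\dots\oplus\mathcal T_{i_l}.$$
On the first summand, let $\varphi$ be the map which gives the exact sequence above.

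Now let $\rho_1,\dots,\rho_l$ be a counter presentation of $M$. All exponents of $\mathcal T_i^{-1}\otimes\mathcal A^a$ are at least $1$, so its sections map onto $R$. Hence for each $j$ there is a map $\mathcal T_{i_j}\to\mathcal F_0$ on $Y_A$ whose restriction to $\operatorname{Spec}R$ is $\rho_j$. Use these maps to define $\varphi$ on the remaining summands.

The image of $H^0(Y_A,\mathcal T_{i_j})$ in $R^{\oplus r}$ is $R_{i_j}\rho_j$. Therefore the cokernel of $H^0(\varphi)$ is $R^{\oplus r}/\sum_jR_{i_j}\rho_j\cong M$. $\square$

## 4. The first higher direct image as a functor

We can now prove the main theorem.

**Theorem 4.1.** *For an $A$-module $M$, the following are equivalent:*

(a) *$M$ is recursively presented;*

(b) *$M\cong H^1(X,\mathcal O_X)$ for some separated $A$-scheme $X$ of finite type;*

(c) *there is a smooth quasi-projective $A$-scheme $X$ such that $H^1(X_B,\mathcal O)\cong M\otimes_AB$ as $B$-modules, naturally in the $A$-algebra $B$.*

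*In (c), the fibers of $X$ may be taken to be geometrically integral and rational, of a dimension which depends only on $A$.*

The following construction will also be used in §5. Let $M$ be recursively presented, and let $\varphi$ be as in (3.1). Suppose given an exact sequence of vector bundles on $\mathbb P^2_{\mathbb Z}$,
$$0\to\mathcal P\to\mathcal P'\to\mathcal Q\to0.$$
On $Y_A\times\mathbb P^2$, tensor it with $\mathcal F_0$ and pull the resulting extension back along $\varphi\boxtimes1$. We obtain an exact sequence of vector bundles
$$0\to\mathcal F_0\boxtimes\mathcal P\to\mathcal V\to\mathcal F_1\boxtimes\mathcal Q\to0.\tag{$**$}$$

**Lemma 4.2.** *Assume that $\mathcal P'$ and $\mathcal Q$ are direct sums of line bundles, and that $H^1(\mathbb P^2_B,\mathcal P_B)\cong B$ naturally in $B$. Then $H^1(Y_B\times\mathbb P^2,\mathcal V_B)\cong M\otimes_AB$ naturally in $B$.*

*Proof.* We have $H^1(\mathbb P^2_B,\mathcal O(k))=0$ for all $k$. By $(*)$, the quotient in $(**)$ has no $H^1$ over $B$, and the subbundle has $H^1$ equal to $H^0(Y_B,\mathcal F_0)$. So the group in question is the cokernel of the connecting map
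$$H^0(Y_B,\mathcal F_1)\otimes_BH^0(\mathbb P^2_B,\mathcal Q_B)\to H^0(Y_B,\mathcal F_0).$$
By the construction of $\mathcal V$, this map is $H^0(\varphi_B)\otimes\partial$, where $\partial:H^0(\mathcal Q_B)\to H^1(\mathcal P_B)=B$ is the connecting map on $\mathbb P^2_B$. Since $H^1(\mathcal P'_B)=0$, the map $\partial$ is surjective. Apply (3.1). $\square$

*Proof (of 4.1).* Clearly (c) implies (b).

Assume (b), and take the Čech complex of a finite affine cover. Its terms are finitely generated rings, and its differentials are computable. So the $1$-cocycles can be listed. The $A$-linear combinations of them which are coboundaries form an r.e. set. This gives (a).

Assume (a). Let $y_0,y_1,y_2$ be the coordinates on $\mathbb P^2$. The Koszul complex of $y_0^4,y_1^4,y_2^4$ gives an exact sequence
$$0\to\mathcal O(-3)\to\mathcal O(1)^{\oplus3}\to\mathcal O(5)^{\oplus3}\to\mathcal O(9)\to0.$$
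Let $\mathcal P$ be the image of the middle map, let $\mathcal P'=\mathcal O(5)^{\oplus3}$, and let $\mathcal Q=\mathcal O(9)$. Then
$$H^1(\mathbb P^2_B,\mathcal P_B)\cong H^2(\mathbb P^2_B,\mathcal O(-3))=B.$$

Form $\mathcal V$ as in $(**)$, and let $X=\mathbb V(\mathcal V)$. This is a tower of vector bundles over $(S^{2n}\times\mathbb P^2)_A$, whose ranks do not depend on $M$. Hence $X$ is smooth and quasi-projective over $A$, and its fibers are as claimed. We have
$$H^1(X_B,\mathcal O)=\bigoplus_{k\ge0}H^1(Y_B\times\mathbb P^2,\operatorname{Sym}^k\mathcal V_B).$$
By (4.2), the summand with $k=1$ is $M\otimes_AB$. By $(*)$, the summand with $k=0$ is zero. It remains to show that the summands with $k\ge2$ are zero.

Since $\mathcal F_0=(\mathcal A^a)^{\oplus r}$, the sequence $(**)$ gives a filtration of $\operatorname{Sym}^k\mathcal V$ whose quotients are
$$(\mathcal A^{ai}\otimes\operatorname{Sym}^j\mathcal F_1)\boxtimes\mathcal G_{ij},\qquad\mathcal G_{ij}=\operatorname{Sym}^i(\mathcal P^{\oplus r})(9j),\qquad i+j=k.$$
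The first factor is standard. By $(*)$, it suffices to show that $H^1(\mathbb P^2_B,\mathcal G_{ij})=0$ when $i+j\ge2$.

If $i=0$, then $\mathcal G_{ij}=\mathcal O(9j)$, and this is clear. Suppose that $i\ge1$. The presentation $\mathcal O(-3)\to\mathcal O(1)^{\oplus3}\to\mathcal P\to0$ induces a presentation
$$\mathcal O(i-4+9j)^{\oplus b_1}\to\mathcal O(i+9j)^{\oplus b_0}\to\mathcal G_{ij}\to0$$
on $\mathbb P^2_B$. Let $\mathcal J$ be the image of the first map. Then $H^1(\mathcal G_{ij})$ embeds in $H^2(\mathcal J)$. Since $H^2$ is right exact on quasi-coherent sheaves on $\mathbb P^2_B$, the group $H^2(\mathcal J)$ is a quotient of $H^2(\mathcal O(i-4+9j))^{\oplus b_1}$. This last group is zero, because $i-4+9j\ge-2$. $\square$

In the next statement, a variety is given by finitely many affine charts together with gluing data.

**Corollary 4.3.** *Let $k$ be $\mathbb Q$ or $\mathbb F_p$. For smooth rational quasi-projective $k$-varieties of a certain fixed dimension, the problem of deciding whether $H^1(X,\mathcal O_X)=0$ is $\Pi^0_2$-complete. In particular, no algorithm halts on exactly those varieties for which this group is zero, and none halts on exactly those for which it is nonzero.*

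*Proof.* The assertion that every cocycle is a coboundary is $\Pi^0_2$.

For an r.e. set $E\subset\mathbb N$, let $M_E$ be the quotient of $\mathbb Z^{\oplus\mathbb N}$ by the basis vectors indexed by $E$. Let $X_E$ be the $\mathbb Z$-scheme constructed above for $M_E$.

This scheme can be computed from an index for $E$. Indeed, $Y$, $\mathcal F_0$ and $\mathcal F_1$ are fixed. The exponent $\kappa_0$ in the proof of (1.1) is computable from the index, and hence so are the $\rho_j$. The lifts required in (3.1) are found by listing the sections of fixed vector bundles on $Y$ until ones with the required restrictions appear. These lifts determine $\mathcal V$ and $X_E$.

By (4.1), $H^1((X_E)_k,\mathcal O)=M_E\otimes k$, which is zero exactly when $E=\mathbb N$. This condition is $\Pi^0_2$-complete [14]. $\square$

**Problem 4.4.** What is the least fiber dimension for which (4.1) holds with $A=\mathbb Z$?

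## 5. Application to the Picard group

**Theorem 5.1.** *An abelian group $G$ is isomorphic to the Picard group of a scheme of finite type over $\mathbb Z$ if and only if it is recursively presented. The scheme may be taken to be a square-zero thickening of an open subscheme of affine space over $\mathbb Z$, and this open subscheme may be chosen independently of $G$.*

**Theorem 5.2.** *There is an integer $b$ with the following property. For every recursively presented abelian group $G$, there is a smooth quasi-projective $\mathbb Z$-scheme $X$, of dimension independent of $G$, such that*
$$\operatorname{Pic}(X)\cong\mathbb Z^b\qquad\text{and}\qquad\operatorname{Pic}(X[\varepsilon])\cong\mathbb Z^b\oplus G.$$

We need two lemmas.

**Lemma 5.3.** *Let $\mathcal F$ be a quasi-coherent sheaf on a scheme $T$. Let $T[\mathcal F]=\mathbf{Spec}(\mathcal O_T\oplus\mathcal F)$, where $\mathcal F$ has square zero. Then*
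$$\operatorname{Pic}(T[\mathcal F])\cong\operatorname{Pic}(T)\oplus H^1(T,\mathcal F).$$

*Proof.* The sheaf of units is $\mathcal O_T^*\times(1+\mathcal F)$, and $1+\mathcal F\cong\mathcal F$. $\square$

**Lemma 5.4.** *Let $X$ be of finite type over $\mathbb Z$, not necessarily separated. Then $\operatorname{Pic}(X)$ is recursively presented.*

*Proof.* For any open $V\subset X$, the ring $\Gamma(V,\mathcal O)$ is the equalizer of two maps between finitely generated rings. To see this, cover $V$ by finitely many affine opens, and do the same for their pairwise intersections. Hence the elements of $\Gamma(V,\mathcal O)$ can be listed, and equality and the ring operations are computable. So are the restriction maps among any finite collection of such rings.

Fix a finite affine cover $\{U_i\}$ of $X$. Consider data of the following kind:

- for each $i$, an idempotent matrix $e_i$ over $\Gamma(U_i,\mathcal O)$, with trace $1$ and with all $2\times2$ minors zero;
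- for each $i,j$, a matrix $g_{ij}$ over $\Gamma(U_i\cap U_j,\mathcal O)$, such that $g_{ii}=e_i$ and $g_{ij}g_{jk}=g_{ik}$ on triple intersections.

The images of the $e_i$ are line bundles, and the $g_{ij}$ glue them to a line bundle on $X$. Every line bundle arises in this way. Listing all such data, we get a list $\mathcal L_0,\mathcal L_1,\dots$ of the elements of $\operatorname{Pic}(X)$.

The tensor product is given by the Kronecker product of matrices. An isomorphism and its inverse are given by finitely many matrices, subject to finitely many equations. Hence the set of $(a,b,c)$ with $\mathcal L_a\otimes\mathcal L_b\cong\mathcal L_c$ is r.e. Apply (1.3) with $A=\mathbb Z$. $\square$

*Proof (of 5.2).* Let $X$ be the scheme constructed in (4.1) for $A=\mathbb Z$ and $M=G$. It is a tower of vector bundles over the regular scheme $S^{2n}\times\mathbb P^2$, so the two schemes have the same Picard group. The latter scheme is obtained from $\mathbb G_m^{2n}\times(\mathbb P^2)^{2n+1}$ by $18n$ blow-ups along smooth connected centers of codimension $2$. Hence $\operatorname{Pic}(X)\cong\mathbb Z^{20n+1}$. Apply (5.3) with $\mathcal F=\mathcal O_X$. $\square$

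*Proof (of 5.1).* The condition is necessary by (5.4).

Let $G$ be recursively presented. Apply the construction $(**)$, with $A=\mathbb Z$ and $M=G$, to the Euler sequence
$$0\to\Omega\to\mathcal O(-1)^{\oplus3}\to\mathcal O\to0$$
on $\mathbb P^2$. By (4.2), the resulting bundle $\mathcal V$ on $Y\times\mathbb P^2$ has $H^1(\mathcal V)\cong G$.

Let $\mathcal M=\mathcal A\boxtimes\mathcal O(1)$. We claim that $H^1(\mathcal V\otimes\mathcal M^m)=0$ for $m\ne0$. This bundle is an extension of $(\mathcal F_1\otimes\mathcal A^m)\boxtimes\mathcal O(m)$ by $(\mathcal F_0\otimes\mathcal A^m)\boxtimes\Omega(m)$, and it suffices to treat these two sheaves.

If $m>0$, the factors on $Y$ are standard, and $H^1(\mathcal O(m))=H^1(\Omega(m))=0$. Apply $(*)$.

If $m<0$, the Euler sequence shows that $\mathcal O(m)$ and $\Omega(m)$ have cohomology only in degree $2$, where it is torsion-free. Apply (2.2), with $\mathbb P^2$ as the first factor. This proves the claim.

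Let
$$f:\ U=\mathbf{Spec}\bigoplus_{m\in\mathbb Z}\mathcal M^m\longrightarrow Y\times\mathbb P^2.$$
By the claim, $H^1(U,f^*\mathcal V)\cong G$. The line bundle $f^*\mathcal M$ is both ample and trivial, so $U$ is quasi-affine. Since $U$ is of finite type over $\mathbb Z$, there is a closed immersion $\iota$ of $U$ into an open subscheme $T$ of an affine space over $\mathbb Z$. Neither $U$ nor $T$ depends on $G$, and $\operatorname{Pic}(T)=0$. By (5.3),
$$\operatorname{Pic}\bigl(T[\iota_*f^*\mathcal V]\bigr)\cong H^1(U,f^*\mathcal V)\cong G.\qquad\square$$

Recall that a set of primes is $\Sigma^0_2$ if it has the form $\{p:\exists i\,\forall j\ \theta(p,i,j)\}$, with $\theta$ decidable. Every r.e. set of primes is of this form, and so is its complement.

**Corollary 5.5.** *A set $\Pi$ of primes has the form $\{p:\operatorname{Pic}(X)\text{ has an element of order }p\}$, for some $X$ of finite type over $\mathbb Z$, if and only if it is $\Sigma^0_2$. One may take $X$ to be smooth and quasi-projective over $\mathbb Z[\varepsilon]/(\varepsilon^2)$.*

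*Proof.* In a recursively presented group, the condition "there exists $g$ with $pg=0$ and $g\ne0$" is $\Sigma^0_2$. By (5.4), this gives one direction.

Conversely, let $\Pi$ be defined by $\theta$. Take generators $g_{p,i}$ with $pg_{p,i}=0$, and impose $g_{p,i}=0$ whenever $\theta(p,i,j)$ fails for some $j$. This group is recursively presented, and it has an element of order $p$ exactly when $p\in\Pi$. Apply (5.2). $\square$

**Corollary 5.6.** *There is a smooth quasi-projective $\mathbb Z$-scheme $X$ such that no algorithm decides whether a line bundle on $X[\varepsilon]$, given by its transition functions, is trivial.*

*Proof.* Let $E$ be r.e. but not recursive, and let $X=X_E$ be as in (4.3). By the proof of (1.1), the $k$-th generator of $M_E$ is represented by $x_1^{c(k)}e_h$, where $c$ is a computable function. Find by search a section $f_k$ of $\mathcal F_0$ which restricts to this element.

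Fix a Čech cocycle $\xi$ which generates $H^1(\mathbb P^2,\mathcal P)$. Then $f_k\otimes\xi$ is a cocycle with values in $\mathcal V$, and hence gives a cocycle for $\mathcal O_X$. The line bundle with transition functions $1+\varepsilon(f_k\otimes\xi)$ is trivial exactly when $k\in E$. $\square$

**Problem 5.7.** Can one take $b=0$ in (5.2)?

We end with some examples. In each row, $X$ is the smooth $\mathbb Z$-scheme which (4.1) attaches to $G$, and $f$ is any computable function from the primes to $\mathbb N$. The last column is the dimension of the subgroup of $\operatorname{Pic}(X[\varepsilon])$ killed by $p$. By the cohomology sequence for multiplication by $p$, it is also the dimension of the cokernel of $H^0(X,\mathcal O)\to H^0(X_{\mathbb F_p},\mathcal O)$.

| $G=H^1(X,\mathcal O_X)$ | $h^1(X_{\mathbb Q},\mathcal O)$ | $h^1(X_{\mathbb F_p},\mathcal O)$ | $\dim_{\mathbb F_p}{}_p\operatorname{Pic}(X[\varepsilon])$ |
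|---|---|---|---|
| $\mathbb Q$ | $1$ | $0$ | $0$ |
| $\mathbb Q^{\oplus\mathbb N}$ | $\infty$ | $0$ | $0$ |
| $\mathbb Q/\mathbb Z$ | $0$ | $0$ | $1$ |
| $\bigoplus_p\mathbb Z/p$ | $0$ | $1$ | $1$ |
| $\bigoplus_p(\mathbb Z/p)^{f(p)}$ | $0$ | $f(p)$ | $f(p)$ |
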